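\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pm}{{\bf P}}
\newcommand{\Em}{{\bf E}}
\newcommand{\tO}{\widetilde O}
\newcommand{\tK}{\widetilde K}
\newcommand{\tV}{\widetilde V}
\newcommand{\Vo}{V^{\circ}}
\newcommand{\bo}{b^{\circ}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem{question}{Question}

\begin{document}

\title{Recurrence of Random Walks in Weakly Disordered\\ Planar Environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

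\begin{abstract}
We prove that a random walk in an elliptic i.i.d.\ environment on $\Z^2$ is recurrent if the single-site law is symmetric and is close in mean to a fixed vector with zero drift. Closeness in mean allows rare anomalies of arbitrary strength, and the required rarity does not depend on their distribution. Without symmetry, we show that a weakly disordered walk is recurrent unless it has a macroscopic bias at some scale. For disorder of any strength, we show that the quenched invariance principle implies recurrence. The proofs follow the effective disorder through all scales, to second order. The second-order coefficient turns out to be exactly critical for recurrence, and the Green's function diverges only because of the fluctuations of a centered sum indexed by the scales.

\medskip\noindent{\it MSC 2020:} 60K37, 60J10, 82B28\\
{\it Keywords:} random walk, random environment, recurrence, rare anomalies, renormalization
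\end{abstract}

\section{Introduction}

This paper extends P\'olya's recurrence theorem to random walks in random environments (RWRE) on $\Z^2$ whose local drifts are random and nonzero. Here is an example. Color the sites independently, blue with probability $p$ and red with probability $1-p$. From a blue site, the walker moves as a simple random walk. Each red site picks one of the four directions at random, once and for all, and sends the walker that way with probability $.97$ and in each other direction with probability $.01$. If $p$ is extremely close to $1$, does the walk return to the origin?

This is an instance of the rare anomaly model of Slonim \cite{Slonim}, which generalizes the two-vertex model of Kalikow \cite{Kalikow}. Slonim showed that sufficiently rare red sites barely affect bounds on the velocity. In our example the velocity is zero by symmetry, and the question is whether the anomalies change the type of the walk. They do not.

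Call a law on transition probability vectors \emph{elliptic} if all four entries are almost surely positive, and \emph{symmetric} if it is invariant under the reflection $e\mapsto-e$ of the steps.

\begin{thm}\label{thm:rare}
There is a $p^*<1$ with the following property. Let $\mu_r$ be any symmetric elliptic law. Let each site of $\Z^2$ independently carry the vector $(\frac14,\frac14,\frac14,\frac14)$ with probability $p>p^*$, and a vector drawn from $\mu_r$ otherwise. Then the walk is almost surely recurrent.
\end{thm}

No moment condition is placed on $\mu_r$, so the red sites may form traps with infinite mean exit time. Theorem \ref{thm:rare} is a special case of Theorem \ref{thm:weak} below.

In dimension one, recurrence was characterized by Solomon \cite{Solomon}. In dimensions $d\ge3$, small isotropic perturbations of simple random walk are well understood through the work of Bricmont and Kupiainen \cite{BK}, Sznitman and Zeitouni \cite{SZ} (for diffusions), and Bolthausen and Zeitouni \cite{BZ}. Those proofs use the fact that the effective disorder decays like a power of the length scale. In the plane it does not. Nonrigorous calculations of Luck \cite{Luck}, Derrida and Luck \cite{DL}, and Fisher \cite{Fisher} predict that its variance decays like the reciprocal of the logarithm of the scale.

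Planar recurrence is known for uniformly elliptic \emph{balanced} environments, where every site has zero drift; see \cite{Lawler} for the invariance principle and \cite[Section 3.3]{Zeitouni} for recurrence. Recent preprints address the directional zero-one law and the ballisticity conjecture \cite{OAI1,OAI2}, and the law of large numbers in two-valued environments \cite{HS26}. They do not decide whether a walk with zero velocity is recurrent. Symmetry alone does not decide it either: the randomly oriented Manhattan lattice, a symmetric environment with long-range correlations, is transient \cite{BP}. We know of no earlier proof of recurrence for general symmetric i.i.d.\ perturbations of the planar simple random walk, however small.

We state the main results in Subsection \ref{subsec:model} and describe the proof in Subsection \ref{subsec:ideas}. Section \ref{sec:prelim} sets up notation and states a finite-size criterion. Sections \ref{sec:step}, \ref{sec:flow} and \ref{sec:green} prove the criterion, and Section \ref{sec:main} deduces the theorems. Section \ref{sec:questions} lists open questions.

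\subsection{Model and main result statements}\label{subsec:model}

An environment is a family $\omega=(\omega^x)_{x\in\Z^2}$ of probability vectors on $\{\pm e_1,\pm e_2\}$. Under $\Pm$, the $\omega^x$ are i.i.d.\ with an elliptic law. Under the quenched law $P^x_\omega$, the walk $(X_n)$ starts at $x$ and steps from $y$ to $y+e$ with probability $\omega^y(e)$. The annealed law is the average of $P^0_\omega$ over $\Pm$. By irreducibility and ergodicity, recurrence has $\Pm$-probability $0$ or $1$.

Call a strip $\{x:|x\cdot\vec u|<r\}$ \emph{biased} if, with annealed probability at least $0.9$, the walk leaves it on the side $x\cdot\vec u>0$. A symmetric law has no biased strips.

\begin{thm}\label{thm:weak}
Let $\pi_0$ be a probability vector with positive entries and zero drift. There is an $\varepsilon>0$ such that, whenever $\Em|\omega^0-\pi_0|\le\varepsilon$, either the walk is almost surely recurrent or there is a biased strip. In particular, if the law of $\omega^0$ is also symmetric, then the walk is almost surely recurrent.
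\end{thm}

For example, Kalikow's two-vertex model is recurrent when $p=\frac12$, the red vector is the reflection of the blue one, and the blue vector is close enough to uniform.

Our other result needs neither weak disorder nor symmetry. Say that the \emph{quenched invariance principle} holds if, for almost every $\omega$, the law of $(X_{\lfloor nt\rfloor}/\sqrt n)_{t\ge0}$ under $P^0_\omega$ converges to that of a driftless Brownian motion with a deterministic nondegenerate covariance.

\begin{thm}\label{thm:qip}
In every elliptic i.i.d.\ environment on $\Z^2$, the quenched invariance principle implies almost sure recurrence.
\end{thm}

An invariance principle says that the walk returns to macroscopic neighborhoods of the origin. The content of Theorem \ref{thm:qip} is that it returns to the origin itself.

\subsection{Main proof ideas}\label{subsec:ideas}

We observe the walk on a sequence of growing scales, passing from level $n$ to level $n+1$ by a factor $\Lambda_n$. Put $\lambda_n=\pi^{-1}\log\Lambda_n$. At level $n$ the walk is a Markov chain whose steps are nearly Gaussian, with a small random drift. Let $\Delta$ be the $2\times2$ covariance matrix of that drift per unit area. To second order, one step of renormalization acts by
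\[
\Delta\longmapsto\Delta+\lambda_n\big((\tr\Delta)\Delta-3\Delta^2\big).
\]
Thus $\tau=\tr\Delta$ decreases by at least $\lambda_n\tau^2/2$, with equality when $\Delta$ is a multiple of the identity. In that case this is the flow predicted in \cite{Luck,DL,Fisher}.

Level $n$ contributes about $\lambda_nm_n$ to the Green's function at the origin, where $m_n$ is a random weight. The ratio $m_{n+1}/m_n$ has mean close to $1$ and variance close to $\lambda_n\tau_n$. Hence $\log m_n$ drifts downward by $\lambda_n\tau_n/2$ per step. In the isotropic case this is exactly the rate at which $\log\tau_n$ decreases, so $m_n$ behaves like $\tau_ne^{S_n}$, where $S_n$ is a centered sum. The Green's function is then comparable to $\sum_n\lambda_n\tau_ne^{S_n}$, and $\sum_n\lambda_n\tau_n$ diverges only logarithmically. There is no room to lose a constant factor in the flow.

To obtain this precision, we expand two consecutive levels in terms of one that lies a fixed number of steps earlier. Every contribution that depends on the details of the coarse-graining cancels in the difference, up to a summable error. We borrow two devices from the higher-dimensional theory: measuring kernels in a H\"older norm, from \cite{SZ}, and taking longer steps near bad regions, from \cite{BZ}.

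\section{Preliminaries}\label{sec:prelim}

From now on the walk is lazy: it stays put with probability $\frac12$ at each step. This changes neither recurrence nor exit laws.

\subsection{Conventions}

Fix $\beta\in(0,\frac1{10}]$. To a small $\delta>0$ we attach the numbers
\[
\Lambda=\lfloor\delta^{-a}\rfloor,\quad N=\Lambda^2,\quad\lambda=\frac{\log\Lambda}{\pi},\quad R=\log^2\frac1\delta,\quad\zeta=\Lambda\sqrt\delta,\quad z=\Lambda^{11}\sqrt\delta .
\]
Constants are chosen in the following order. Exponents written $\Lambda^{O(1)}$ are absolute. An absolute integer $J\ge10$ is chosen larger than finitely many of these exponents. Then $a>0$ is chosen so small that every factor written $\Lambda^{O(1)}$ or $\Lambda^{O(J)}$ is at most $\delta^{-1/10}$. Next, $q\ge100/(a\beta)$ is an even integer. Finally, $\delta$ is sufficiently small. None of these choices depends on the law of the environment.

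An error is \emph{negligible} if it is $O(\delta^A)$ for every $A$; an example is $e^{-cR}$. We write $X\lesssim Y$, or $X=\tO(Y)$, if $|X|\le CR^CY$ up to a negligible error. Note that $R^C$ is eventually smaller than any fixed power of $\Lambda$.

We view $\Z^2$ through an invertible linear map of norm at most $\delta$, and call the image $S$. Balls $B(x,r)$ are Euclidean in these coordinates. The symbol $\int dx$ means summation over $S$, multiplied by the area of a fundamental cell. Let $g_s$ be the centered Gaussian density with covariance $s\,\Id$, and let $P$ be the Markov kernel on $S$ with weights proportional to $g_1(x-y)$. By Poisson summation, $P^m$ has kernel $g_m(x-y)$ for $1\le m\le\delta^{-10}$, up to a relative error that is negligible together with its derivatives. We ignore such errors.

For $f:S\to\R$ and a set $B$, put
\[
\|f\|_B=\sup_B|f|+\sup_{x\ne y\in B}\frac{|f(x)-f(y)|}{|x-y|^\beta},\qquad\|f\|=\|f\|_S .
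\]
Moments over the environment are written $\|\cdot\|_{L^q}$.

\subsection{Kernels}

A \emph{stopping kernel of range $r$} is a Markov kernel $K$ of the following kind. The measure $K(x,\cdot)$ is the law of the walk from $x$ at an almost surely finite randomized stopping time, which is at least $1$ and up to which the walk stays in $B(x,r)$. The stopping rule depends only on the environment in $B(x,r)$ and commutes with translations. By ellipticity, the $K$-chain leaves every finite set. We call $K$ \emph{admissible} if it has range $R$ and the annealed step $\Em K(0,\cdot)$ has covariance $\Id$.

For such a kernel, write
\[
V=K-P,\qquad\bar V=\Em V,\qquad\Vo=V-\bar V .
\]
Let $b(x)=\sum_yK(x,y)(y-x)$ be the drift, and put $\bo=b-\Em b$ and $\nu=|\Em b|$. The \emph{defect} at $x$ is
\[
Z(x)=\sup_{\|f\|\le1}\|Vf\|_{B(x,1)}+\Big(\sup_{|f|\le1}\|Kf\|_{B(x,1)}-10\Big)_+,\qquad Z^*=\max_{B(0,1)}Z .
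\]
It depends only on the environment in $B(x,R+1)$. Cutting off a function $f$ of polynomial growth, and using $V1=0$, we get
\begin{equation}\label{eq:local}
\|Vf\|_{B(x,1)}\le CZ(x)\,\|f-f(x)\|_{B(x,2R)}
\end{equation}
up to a negligible error from the tail of $P$. For smooth $f$ this gives
\begin{equation}\label{eq:taylor}
Vf(x)=b(x)\cdot\nabla f(x)+\tO\Big(Z(x)\sup_{B(x,2R)}|\nabla^2f|\Big).
\end{equation}
The same holds for $\Vo$, with $\bo$ and $Z+\Em Z$ in place of $b$ and $Z$.

For deterministic $f$, the variable $\Vo f(x)$ is centered and depends only on the environment in $B(x,R)$. We call a variable \emph{local} if it depends on the environment within distance $O(R)$ of one point. A joint cumulant of boundedly many local variables vanishes unless all their points lie within $O(R)$ of one another.

For stationary vector fields $F,G$, define the matrix
\[
\la F,G\ra=\int\operatorname{Cov}\big(F(0),G(x)\big)\,dx .
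\]
If $Q$ is a deterministic convolution operator with $Q1=c$, then
\begin{equation}\label{eq:ward}
\la QF,G\ra=c\,\la F,G\ra\qquad\text{and}\qquad\int Qf=c\int f .
\end{equation}
This applies with $c=1$ to $P^i$. By stationarity, it applies with $c=0$ to $\bar V$, to $\Em[VP^iV]$, and to $\Em[\Vo P^i\Vo]$.

Define
\[
\Delta=\la b,b\ra,\qquad\tau=\tr\la Kb,Kb\ra,\qquad\kappa=\sup\Big|\Em\prod_{i=1}^3\Vo f_i(x_i)\Big|,
\]
where the supremum is over all points $x_i$ and all deterministic $f_i$ with $\|f_i\|\le1$. An admissible kernel is \emph{controlled} if
\begin{equation}\label{eq:controlled}
\|Z^*\|_{L^q}\le\zeta,\qquad\kappa\le\Lambda^{C_0}\delta^2,\qquad\tau\le2\delta,
\end{equation}
where $C_0$ is an absolute constant fixed in Proposition \ref{prop:step}. Since $Kb=Pb+Vb$, a controlled kernel has $\tr\Delta=\tau+O(\delta^{1.4})$. By Markov's inequality, the \emph{good event}
\[
\mathcal G=\{Z\le z\text{ on }B(0,1/\delta)\}
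\]
satisfies $\Pm(\mathcal G^c)\le C\delta^{-2}\Lambda^{-10q}\le\delta^{200}$.

\begin{lem}\label{lem:expand}
Let $K$ be controlled, $k\le\Lambda^{O(J)}$ and $r\ge10kR$. If $Z\le z$ on $B(0,r)$, then on $B(0,r/2)$,
\[
K^k=P^k+\sum_{i+j=k-1}P^iVP^j+\sum_{h+i+j=k-2}P^hVP^iVP^j+\cdots .
\]
For $l\le3$, the sum of the terms with exactly $l$ factors $V$, and the sum of those with at least $l$, each have operator norm at most $(Ckz)^l$ for $\|\cdot\|$. This holds up to errors that are negligible in $L^{q/3}$, and in $L^q$ if only the linear term is separated out.
\end{lem}

\begin{proof}
Multiply $V$ on the left by a Lipschitz cutoff supported in $B(0,r)$ and equal to $1$ on $B(0,3r/4)$. This does not change $K^k$ on $B(0,r/2)$, and the new $V$ has norm at most $Cz$. Since $P$ has norm $1$, the bounds follow. Removing the cutoff from a term changes it by Gaussian tails multiplied by products of defects.
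\end{proof}

Apart from the $L^q$ estimate in Proposition \ref{prop:step}, we use these expansions only in moments of order at most four. All the quantities involved have $L^8$ norm at most $1/\delta$. By H\"older's inequality, the complement of a good event then contributes $O(\delta^{10})$, and we will not mention this each time.

\begin{lem}\label{lem:normalize}
Let $K$ be a stopping kernel of range $R/2$, in coordinates given by a map of norm at most $\delta/2$. Suppose $\|Y\|_{L^q}\le\delta^{1/4}$ and, for all $f$,
\begin{equation}\label{eq:Y}
\|Kf-Pf\|_{B(0,5)}\le Y\|f\|,\qquad\|Kf\|_{B(0,5)}\le(5+Y)\sup|f| .
\end{equation}
Let $\Sigma$ be the covariance of the annealed step. Then $\Sigma=\Id+\tO(\Em Y)$. In the coordinates $\Sigma^{-1/2}x$, the kernel is admissible and $\|Z^*\|_{L^q}\lesssim\|Y\|_{L^q}$.
\end{lem}

\begin{proof}
Apply the first bound in \eqref{eq:Y} to truncated polynomials of degree at most two. The change of coordinates multiplies norms by $1+o(1)$, and changes the reference Gaussian kernel by an operator of norm $O(|\Sigma-\Id|)$.
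\end{proof}

The next three sections prove the following criterion.

\begin{prop}\label{prop:criterion}
For each $\beta\in(0,\frac1{10}]$, the following holds for all small enough $\delta$. Suppose there is a kernel as in Lemma \ref{lem:normalize} with $\|Y\|_{L^q}\le\delta$. Then either the walk is almost surely recurrent, or there is a biased strip containing the ball $B(0,1)$ of that kernel's coordinates.
\end{prop}

\section{One renormalization step}\label{sec:step}

Let $K$ be controlled. For $y\in S$, set $K_{[y]}=K$ if $Z(y)\le R^{-5}$. Otherwise, let $K_{[y]}(x,\cdot)$ be the exit law from $B(y,20R)$ of the $K$-chain started at $x$. Fix a Lipschitz $\chi\ge0$ supported in $B(0,1)$ with $\int\chi=1$, and put
\[
\tK f(x)=\int\chi(x-y)\,K_{[y]}f(x)\,dy,\qquad\tV=\tK-P .
\]
A step of the new kernel $K'$ consists of one $\tK$-step followed by $N-1$ more. It is stopped early if the chain gets farther than $R\Lambda/5$ from its position after the first step. Thus $K'$ is a stopping kernel of range $R\Lambda/4$.

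Write $\|f\|_\Lambda$ for the norm in the coordinates $x/\Lambda$, so that $\|f\|\le\|f\|_\Lambda\le\Lambda^\beta\|f\|$. Write $\|f\|_{\Lambda,0}$ for its restriction to $B(0,5\Lambda)$. If $\|f\|_\Lambda\le1$, then
\begin{equation}\label{eq:grad}
|\nabla P^jf|\lesssim\Lambda^{-\beta}j^{(\beta-1)/2}\qquad(j\ge1).
\end{equation}
Let $\mathcal B=B(0,\Lambda^3)$. Let $Z_1$ be the maximum of $Z$ on $\mathcal B$, attained at $x_*$, and let $Z_2$ be its maximum on $\mathcal B\setminus B(x_*,3R)$. Our first lemma is deterministic. It says that a single bad spot has little effect at the next level.

\begin{lem}\label{lem:bad}
Put $Y_0=\Lambda^{-1/5}Z_1+\Lambda^3(1+Z_1)Z_2$. Then
\[
\|K'f-P^Nf\|_{\Lambda,0}\lesssim Y_0\ \text{ if }\|f\|_\Lambda\le1,\qquad
\|K'f-P^{N-1}\tK f\|_{\Lambda,0}\lesssim Y_0\ \text{ if }|f|\le1 .
\]
If $Z_2\le\Lambda^{-5/2}$, early stopping has negligible probability from every point of $B(0,6\Lambda)$.
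\end{lem}

\begin{proof}
If $K_{[y]}$ is an exit law, then $h=K_{[y]}f$ satisfies $h=Kh$ on $B(y,1)$. So in all cases $\|K_{[y]}f\|_{B(y,1)}\le(10+Z(y))\sup|f|$, and therefore
\begin{equation}\label{eq:smooth}
\|\tK f\|_{B(x,1)}\le C\Big(1+\max_{B(x,2)}Z\Big)\sup|f| .
\end{equation}
This proves the lemma if $Z_2>\Lambda^{-5/2}$, so assume $Z_2\le\Lambda^{-5/2}$.

Let $D=B(x_*,7R)$. Off $D$ we have $\tV=V$, and \eqref{eq:local} holds with $Z_2$. On $D$, the bound \eqref{eq:local} holds for $\tV$ with $R^CZ_1$ in place of $Z(x)$ and radius $25R$. This follows from \eqref{eq:smooth}, because $\tK$ differs from $K$ only if $Z_1>R^{-5}$.

\begin{claim}\label{claim:visits}
From any point of $B(0,\Lambda^3/2)$, the $\tK$-chain makes on average at most $R^3$ visits to $D$ in $N$ steps.
\end{claim}

Let $F(x)=\log(1+|x-x_*|^2/R^2)$. This function is subharmonic, with Laplacian at least $c/R^2$ near $D$ and Lipschitz constant $1/R$. Off $D$, \eqref{eq:local} gives $\tK F-F\ge-1/N$. On $D$ we have $K_{[y]}F-F\ge c/R^2$ for every relevant $y$. Indeed, if $Z(y)\le R^{-5}$ this follows from \eqref{eq:local}. Otherwise $y\in B(x_*,3R)$, and the exit point is at distance at least $17R$ from $x_*$. Since $0\le F\le C\log\Lambda$ on $\mathcal B$, Claim \ref{claim:visits} follows.

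By the Markov property, more than $R^5$ visits have negligible probability. Without that many visits, the drifts sum to $O(R^6)$ and the conditional variances sum to $O(N)$. The steps have size $O(R)$. Freedman's inequality \cite{Freedman} now bounds the probability of early stopping by a negligible quantity. By \eqref{eq:smooth}, we may replace $K'$ by $\tK^N$.

We use the identity
\begin{equation}\label{eq:duhamel}
\tK^t-P^t=\sum_{i<t}\tK^i\,\tV P^{t-1-i}.
\end{equation}
Apply it to a bump around $B(x_*,s)$ with Lipschitz constant $1/s$, where $s=\Lambda^{2/3}$. By Claim \ref{claim:visits}, for $x\in B(0,6\Lambda)$ and $N/2\le t\le N$,
\[
\tK^t\big(x,B(x_*,s)\big)\lesssim s^2/N+1/s\lesssim\Lambda^{-2/3}.
\]
In $\Lambda^{3/5}$ steps the chain moves less than $s/2$. So the expected number of visits to $D$ during the last $\Lambda^{3/5}$ steps before time $N-1$ is $\tO(\Lambda^{-2/3})$.

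Now suppose that either $\|h\|\le1$, or $h=\tK f$ with $|f|\le1$. For every $j\ge0$,
\[
|\tV P^jh|\lesssim\min(1,Z_1)(1+j)^{-1/2}\ \text{ on }D,\qquad|\tV P^jh|\lesssim Z_2\ \text{ off }D .
\]
For $j=0$ and $h=\tK f$, we used \eqref{eq:smooth} off $D$ and when $Z_1\le1$, and the bound $|\tV h|\le2$ otherwise. Split \eqref{eq:duhamel} at $j=\Lambda^{3/5}$ to get
\[
\sup_{B(0,6\Lambda)}\big|\tK^{N-1}h-P^{N-1}h\big|\lesssim\min(1,Z_1)\Lambda^{-3/10}+NZ_2 .
\]
Finally, write
\[
\tK^Nh-P^Nh=\tK(\tK^{N-1}-P^{N-1})h+\tV P^{N-1}h .
\]
The last term has local norm $\tO(Z_1/\Lambda)$. Apply \eqref{eq:smooth} to the other term, and multiply by $\Lambda^\beta\le\Lambda^{1/10}$ to change norms. This gives the first assertion. The same computation with $N-1$ in place of $N$ and $h=\tK f$ gives the second.
\end{proof}

Next we bound the linear term $L=\sum_{i+j=N-1}P^iVP^j$. Only the variance of the drift survives at full strength.

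\begin{lem}\label{lem:linear}
If $\nu\le\sqrt\delta/\Lambda$, then
\[
\Big\|\sup_{\|f\|_\Lambda\le1}\|Lf\|_{\Lambda,0}\Big\|_{L^q}\lesssim\Lambda^{6/q}\big(\sqrt\delta+\Lambda^{-\beta}\zeta\big).
\]
\end{lem}

\begin{proof}
For $1\le m\le N$, the operator $T_m=P^mVP^m$ has kernel
\[
T_m(x,x')=\int g_m(x-y)\,V[g_m(\cdot-x')](y)\,dy .
\]
We claim that
\begin{equation}\label{eq:Tm}
\|T_m(x,x')\|_{L^q}\lesssim(\sqrt\delta+\zeta m^{-1/6})\,m^{-2},
\end{equation}
with Gaussian decay for $|x-x'|>R\sqrt m$.

The annealed step has covariance $\Id$. So a Taylor expansion to third order bounds the mean of $T_m(x,x')$ by $\tO(\nu m^{-3/2}+\zeta m^{-5/2})$. By \eqref{eq:taylor}, the centered part is $\int\varphi\cdot\bo$, where $\varphi(y)=g_m(x-y)\nabla g_m(y-x')$, plus an integral of centered local variables of size $\zeta m^{-3}$. Both integrals extend over an area $\tO(m)$, and $|\varphi|\lesssim m^{-5/2}$. The variance of $\int\varphi\cdot\bo$ is
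\[
\int\varphi\cdot\Delta\varphi+\tO(\zeta^2m^{-9/2})\lesssim(\delta+\zeta^2m^{-1/2})\,m^{-4},
\]
and its $k$th cumulant is $\tO(\zeta^km^{1-5k/2})$. The other integral has $k$th cumulant $\tO(\zeta^km^{1-3k})$. Writing the $q$th moment in terms of cumulants proves \eqref{eq:Tm}.

Since $T_m1=0$, we have $|T_mh|\le\operatorname{Lip}(h)\,U_m$, where $U_m(x)=\int|T_m(x,x')|\,|x-x'|\,dx'$. By \eqref{eq:Tm}, $\|U_m(x)\|_{L^q}\lesssim(\sqrt\delta+\zeta m^{-1/6})m^{-1/2}$.

For $i,j\ge2$, take $m=\lfloor\min(i,j)/2\rfloor$ and write $P^iVP^j=P^{i-m}T_mP^{j-m}$. By \eqref{eq:grad} and H\"older's inequality, for $\|f\|_\Lambda\le1$,
\[
\|P^iVP^jf\|_{\Lambda,0}\lesssim\Big(\frac{\Lambda}{\sqrt i}\Big)^\beta\Lambda^{-\beta}j^{(\beta-1)/2}\Big(\int_{\mathcal B}U_m^q\Big)^{1/q}.
\]
These terms therefore contribute, in $L^q$,
\[
\lesssim\Lambda^{6/q}\sum_{i+j=N-1}i^{-\beta/2}j^{(\beta-1)/2}m^{-1/2}\big(\sqrt\delta+\zeta m^{-1/6}\big)\lesssim\Lambda^{6/q}\big(\sqrt\delta+\Lambda^{-\beta}\zeta\big).
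\]
The four terms with $\min(i,j)\le1$ are $\tO(\Lambda^{-\beta}Z_1)$ by \eqref{eq:local}, and $\|Z_1\|_{L^q}\lesssim\Lambda^{6/q}\zeta$.
\end{proof}

Define the next parameter by
\begin{equation}\label{eq:delta}
\delta'=\delta-\tfrac12\lambda\delta^2+\Lambda^{-1/2}\delta^2 .
\end{equation}
We give $K'$ the coordinates obtained by dividing by $\Lambda$ and then normalizing the annealed covariance as in Lemma \ref{lem:normalize}.

\begin{prop}\label{prop:step}
If $K$ is controlled and $\nu\le\sqrt\delta/\Lambda$, then $K'$ is admissible for $\delta'$ and satisfies the first two bounds in \eqref{eq:controlled}.
\end{prop}

\begin{proof}
We verify \eqref{eq:Y} in the coordinates $x/\Lambda$. Note that $\|P^{N-1}h\|_\Lambda\le4\sup|h|$.

On $\{Z_1\le z\}$ we have $\tK=K$ in $\mathcal B$, away from its boundary. Lemmas \ref{lem:expand} and \ref{lem:bad} then give
\begin{equation}\label{eq:onestep}
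K'-P^N=L+O(\Lambda^{O(1)}\delta)
\end{equation}
in operator norm. Also $Y_0=o(1)$ on this event, so the second bound in \eqref{eq:Y} holds with $Y=0$.

On $\{Z_1>z\}$, Lemma \ref{lem:bad} lets us take $Y\lesssim Y_0$. Defects at distance greater than $3R$ are independent, and so are their maxima over unit balls. Hence $\|Z_1Z_2\|_{L^q}\lesssim\Lambda^{12/q}\zeta^2$. Since $1+Z_1\le2Z_1/z$ on this event,
\[
\big\|Y_0\mathbf 1_{\{Z_1>z\}}\big\|_{L^q}\lesssim\Lambda^{-1/5+6/q}\zeta+\Lambda^{3+12/q}\zeta^2/z\lesssim\Lambda^{-1/6}\zeta .
\]
Together with Lemma \ref{lem:linear}, this gives $\|Y\|_{L^q}\lesssim\Lambda^{-\beta/2}\zeta$. Lemma \ref{lem:normalize} yields the first bound in \eqref{eq:controlled}.

For the second bound, let $\|f\|_\Lambda\le2$. Write
\[
Lf(x)=VP^{N-1}f(x)+\int Vf_y(y)\,dy,\qquad f_y=\sum_{1\le i<N}g_i(x-y)\,P^{N-1-i}f .
\]
By \eqref{eq:grad}, $\|f_y-f_y(y)\|_{B(y,2R)}\lesssim1/\Lambda$, and only $|y-x|\le R\Lambda$ matters. The same bound holds for $P^{N-1}f$. Hence a joint third cumulant of three such linear terms is $\tO(\Lambda^2\Lambda^{-3}\kappa)$. The linear terms have $L^3$ norm at most $\Lambda^{O(1)}\sqrt\delta$, and the error in \eqref{eq:onestep} has $L^3$ norm at most $\Lambda^{O(1)}\delta$. Therefore
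\[
\kappa'\lesssim\kappa/\Lambda+\Lambda^{O(1)}\delta^2 .
\]
Take $C_0$ larger than the last exponent.
\end{proof}

\section{The flow of the disorder}\label{sec:flow}

Let $K_0$ be the normalized kernel of Proposition \ref{prop:criterion}, and let $\delta_0=\delta$. Since $\|Z^*\|_{L^q}\lesssim\delta_0$, this kernel is controlled and has $\tau_0\le\delta_0/2$. Define $K_{n+1}=K_n'$ and $\delta_{n+1}=\delta_n'$ for as long as Proposition \ref{prop:step} applies. Quantities at level $n$ get a subscript $n$.

By \eqref{eq:delta}, $\delta_n\le1/(n+\delta_0^{-1})$, so $\sum_n\delta_n^{1+c}<\infty$ for every $c>0$. Taking logarithms in \eqref{eq:delta} gives
\begin{equation}\label{eq:sumdelta}
\sum_{k<n}\tfrac12\lambda_k\delta_k=\log\frac{\delta_0}{\delta_n}+O(1).
\end{equation}

\subsection{Comparing two consecutive levels}

Fix a base level $n$. We work in its coordinates and drop its subscript. For $1\le j\le J+1$, let $t_j=N_nN_{n+1}\cdots N_{n+j-1}\le\Lambda^{O(J)}$. On the good events of the levels $n,\dots,n+j-1$, Lemma \ref{lem:bad} shows that
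\[
K_{n+j}(x,\cdot)=K^{t_j}(x,\cdot)\qquad(|x|\le\delta^{-1/2})
\]
up to a negligible error in total variation. Let $t_j\Sigma_j$ be the annealed covariance of $K_{n+j}$. Up to an orthogonal map, the coordinates of level $n+j$ are $(t_j\Sigma_j)^{-1/2}x$.

Given $t=t_j$ and a shift $0\le s\le t/\Lambda$, let $w_i$ be the proportion of the integers in $[t+s,2t+s)$ that exceed $i$. Put $\Gamma=\sum_{i\ge0}w_iP^i$. We mark the objects for $j=J$ and $j=J+1$ by $-$ and $+$, and put
\[
\gamma=\Gamma_+-\Gamma_-,\qquad\gamma'=\Gamma_++\Gamma_--2P^0,\qquad W_{ij}=w^+_{i+j+1}-w^-_{i+j+1},\qquad\lambda_*=\lambda_{n+J}.
\]
Only powers $P^i$ with $i\ge t_-$ occur in $\gamma$, and $W_{ij}=0$ unless $i+j\ge t_--1$. For $r=1,2$, the kernels satisfy
\[
|\nabla^r\gamma(x)|\lesssim(\sqrt{t_-}+|x|)^{-r},\qquad|\nabla^r\gamma'(x)|\lesssim(1+|x|)^{-r},
\]
with Gaussian decay beyond $R\sqrt{t_+}$. Since $t_-\ge\Lambda^{2J}$, our choice of $J$ gives
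\begin{equation}\label{eq:Jlarge}
(\kappa+\zeta^4)\,t_-^{-1/2}\le\delta^2/\Lambda,\qquad\zeta^2t_-^{-1/2}\le\delta/\Lambda .
\end{equation}

We will need two integrals:
\begin{equation}\label{eq:log}
\begin{aligned}
\int\partial_k\gamma\,\partial_l\gamma'&=\lambda_*\mathbf 1_{\{k=l\}}+\tO(1/\Lambda),\\
\sum_{i,j\ge1}W_{ij}\int\partial_kg_i\,\partial_lg_j&=\lambda_*\mathbf 1_{\{k=l\}}+\tO(1/\Lambda).
\end{aligned}
\end{equation}
To check them, use $\int\partial_kg_i\,\partial_lg_j=\mathbf 1_{\{k=l\}}/(2\pi(i+j)^2)$. Both left sides are then Riemann sums for
\[
\frac1{2\pi}\int_0^\infty\!\!\int_0^\infty\frac{F(u/t_+,v/t_+)-F(u/t_-,v/t_-)}{(u+v)^2}\,du\,dv=\frac1{2\pi}\log\frac{t_+}{t_-}=\lambda_*,
\]
where $F$ is Lipschitz, compactly supported, and equal to $1$ near the origin. The shifts $s$ change $F$ by $O(1/\Lambda)$.

\begin{prop}\label{prop:flow}
Suppose Proposition \ref{prop:step} applies at the levels $n,\dots,n+j-1$, where $j\le J+1$.
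\begin{enumerate}
\item[(a)] We have $\tau_{n+j}=\tau_n+O(\delta^{1.4})$.
\item[(b)] If $j=J+1$ and $\nu_n\le\delta^{0.9}$, then $\Sigma_+-\Sigma_-=\tO(\delta/\Lambda)$ and
\[
\tau_{n+J+1}\le\tau_{n+J}-\tfrac12\lambda_*\tau_{n+J}^2+\tO(\delta^2/\Lambda).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Take $s=0$ and $t=t_j$. On the good events, the field $K_{n+j}b_{n+j}$, written in the base coordinates, is $tB_j$, where $B_j=t^{-1}\sum_{t\le k<2t}K^kb$. Changing variables,
\begin{equation}\label{eq:tauj}
\tau_{n+j}=(\det\Sigma_j)^{-1/2}\tr\big(\Sigma_j^{-1}\la B_j,B_j\ra\big)+O(\delta^{5}).
\end{equation}
Expand $B_j$ by Lemma \ref{lem:expand}. By \eqref{eq:ward}, we may delete the leading powers of $P$ and center the leading factor $V$. Products of five or more factors $V$ or $b$ contribute at most $\Lambda^{O(J)}z^5\le\delta^{2.4}$. Writing $\operatorname{Sym}$ for the symmetric part of a matrix, we get
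\begin{equation}\label{eq:BB}
\begin{aligned}
\la B_j,B_j\ra=\Delta&+2\operatorname{Sym}\la b,\Vo\Gamma b\ra+\la\Vo\Gamma b,\Vo\Gamma b\ra\\
&+2\operatorname{Sym}\sum_{i,i'\ge0}w_{i+i'+1}\la b,\Vo P^iVP^{i'}b\ra+O(\delta^{2.4}).
\end{aligned}
\end{equation}
Thus $\la B_j,B_j\ra=\Delta+O(\delta^{1.4})$. Similarly $\Sigma_j=\Id+O(\delta^{0.4})$, and (a) follows.

We prove (b) in four claims. Since $V$ kills constants, we may replace $b$ by $\bo$ throughout.

\begin{claim}\label{claim:Sigma}
We have $\Sigma_+-\Sigma_-=\tO(\delta/\Lambda)$.
\end{claim}

Expand $\Em K^t(x\otimes x)(0)$ to second order in $V$. The annealed step has covariance $\Id$, so the terms containing $\bar V$ contribute at most $\Lambda^{O(J)}\nu^2$. The square of the mean displacement is $O(\delta^{1.4})$. A convolution operator that kills constants maps $x\otimes x$ to an affine function, which $P$ preserves. Hence
\[
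\Sigma_j=\Id+\sum_{i\ge0}\Big(1-\frac{i+1}{t_j}\Big)_+s_i+O(\delta^{1.4}),\qquad s_i=\Em\big[\Vo P^i\Vo(x\otimes x)\big](0).
\]
The two factors $\Vo$ are independent unless they act within $O(R)$ of each other. So \eqref{eq:local} gives $s_i\lesssim\zeta^2(1+i)^{-3/2}$. Summing and using \eqref{eq:Jlarge} proves Claim \ref{claim:Sigma}.

\begin{claim}\label{claim:third}
We have $\la b,\Vo\gamma b\ra=\tO(\delta^2/\Lambda)$.
\end{claim}

This is an integral of third moments of $\bo(x)$, $\Vo[\gamma(\cdot-y)](0)$ and $\bo(y)$. They vanish unless $|x|,|y|=O(R)$, and are then $\tO(\kappa\sup|\nabla\gamma|)$. Now use \eqref{eq:Jlarge}.

\begin{claim}\label{claim:square}
We have $\la\Vo\Gamma_+b,\Vo\Gamma_+b\ra-\la\Vo\Gamma_-b,\Vo\Gamma_-b\ra=\lambda_*\big((\tr\Delta)\Delta-\Delta^2\big)+\tO(\delta^2/\Lambda)$.
\end{claim}

The left side is the symmetric part of $\la\Vo\gamma b,\Vo\gamma'b\ra+2\la\Vo\gamma b,\Vo b\ra$. The field $\Vo b$ is local, so the second term is $\tO(\zeta^4\sup|\nabla\gamma|)$ by the argument for Claim \ref{claim:third}. The first term is the integral over $x,y,y'$ of
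\[
\operatorname{Cov}\Big(\Vo[\gamma(\cdot-y)](0)\,\bo(y),\ \Vo[\gamma'(\cdot-y')](x)\,\bo(y')\Big).
\]
This covariance is the sum of a fourth cumulant and two products of pair covariances. The cumulant vanishes unless all four points are within $O(R)$ of one another, so it contributes $\tO(\zeta^4\sup|\nabla\gamma|)$.

In the two products, replace $\Vo$ by $\bo\cdot\nabla$ using \eqref{eq:taylor}. Then move the arguments of $\gamma$ and $\gamma'$ by $O(R)$, so that paired points coincide. By the kernel bounds, these changes cost
\[
\lesssim\zeta^4\int\big(|\nabla^2\gamma|\,|\nabla\gamma'|+|\nabla\gamma|\,|\nabla^2\gamma'|\big)\lesssim\zeta^4t_-^{-1/2}.
\]
Pairing $0$ with $x$ and $y$ with $y'$ leaves the matrix with entries
\[
\Delta_{\alpha\alpha'}\sum_{k,l}\Delta_{kl}\int\partial_k\gamma(-y)\,\partial_l\gamma'(-y)\,dy .
\]
Pairing $0$ with $y'$ and $y$ with $x$ leaves
\[
\sum_{k,l}\Delta_{k\alpha'}\Delta_{\alpha l}\int\partial_k\gamma(-y)\,\partial_l\gamma'(y)\,dy .
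\]
The gradients are odd, so \eqref{eq:log} proves Claim \ref{claim:square}.

\begin{claim}\label{claim:cubic}
We have $\sum_{i,j\ge0}W_{ij}\la b,\Vo P^iVP^jb\ra=-\lambda_*\Delta^2+\tO(\delta^2/\Lambda)$.
\end{claim}

Split the middle factor as $\bar V+\Vo$. The operator $\sum W_{ij}P^i\bar VP^j$ has a smooth deterministic kernel of size at most $\Lambda^{O(J)}\zeta$. As in Claim \ref{claim:third}, it contributes at most $\Lambda^{O(J)}\kappa\zeta\le\delta^{2.4}$. So we may use $\Vo$.

If $i=0$ or $j=0$, merge the two adjacent factors into one local factor. Its mean contributes nothing, by \eqref{eq:ward} or because $\Vo1=0$. Three centered local factors remain, and their total contribution is $\tO(\zeta^4\sum_{k\ge t_--1}k^{-3/2})=\tO(\zeta^4t_-^{-1/2})$.

For $i,j\ge1$ there are four centered local factors. Their fourth cumulant contributes $\tO(\zeta^4\sum|W_{ij}|\,i^{-3/2}j^{-3/2})=\tO(\zeta^4t_-^{-1/2})$. Two of the three pairings vanish exactly. Pairing the two operators $\Vo$ gives zero by \eqref{eq:ward}. Pairing the second $\Vo$ with the final $\bo$ gives a constant, which the first $\Vo$ kills.

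In the remaining pairing, the first $\Vo$ is paired with the final $\bo$, and the second $\Vo$ with the outer $\bo$. Make the same replacements as in Claim \ref{claim:square}. For given $i,j$, the cost is $\tO(\zeta^4)$ times
\[
\int\big(|\nabla^2g_i|\,|\nabla g_j|+|\nabla g_i|\,|\nabla^2g_j|\big)\lesssim\min(i,j)^{-1}\max(i,j)^{-3/2},
\]
which sums to $\tO(\zeta^4t_-^{-1/2})$. What remains has entries
\[
\sum_{i,j\ge1}W_{ij}\sum_{k,l}\Delta_{k\alpha}\Delta_{l\alpha'}\int\partial_kg_i(-y)\,\partial_lg_j(y)\,dy,
\]
and \eqref{eq:log} proves Claim \ref{claim:cubic}.

Inserting the four claims in \eqref{eq:tauj} and \eqref{eq:BB}, we get
\[
\tau_{n+J+1}-\tau_{n+J}=\lambda_*\big((\tr\Delta)^2-3\tr\Delta^2\big)+\tO(\delta^2/\Lambda).
\]
A symmetric $2\times2$ matrix satisfies $\tr\Delta^2\ge\frac12(\tr\Delta)^2$. Also $\tr\Delta=\tau_{n+J}+O(\delta^{1.4})$ by (a). This proves (b).
\end{proof}

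\subsection{The two alternatives}

\begin{lem}\label{lem:alternative}
Either there is a biased strip as in Proposition \ref{prop:criterion}, or every $K_n$ is controlled, with $\tau_n\le\delta_n$ and $\nu_n\le\delta_n^{0.9}$.
\end{lem}

\begin{proof}
As long as $\nu_n\le\delta_n^{0.9}$, the next kernel is controlled and has $\tau_{n+1}\le\delta_{n+1}$. For the first $J$ steps this follows from Proposition \ref{prop:flow}(a) and $\tau_0\le\delta_0/2$. Afterwards it follows from part (b) and \eqref{eq:delta}, since $\tau-\frac12\lambda\tau^2$ is increasing on $[0,\delta]$.

Suppose $\nu>\delta^{0.9}$ at some level. By Lemma \ref{lem:expand}, $\Em K^kb=\Em b+O(\Lambda^{O(1)}\delta)$ for $k<N$. Therefore
\[
\nu'=(1+o(1))\Lambda\nu+O(\delta^{0.9})\ge\Lambda\nu/2 .
\]
Continue renormalizing while $\nu\le\sqrt\delta/\Lambda$. This lasts $O(1/a)$ steps, during which $\tau\le2\delta$ by Proposition \ref{prop:flow}(a). We thus reach a controlled kernel $K$ with $\nu>\sqrt\delta/\Lambda$.

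Let $t=\Lambda^{30}$. On $\mathcal G$, the drift of $K^t$ on $B(0,1/(2\delta))$ is
\[
t\,\Em b+\sum_{k<t}P^k\bo+O(\delta^{0.9}).
\]
At each point the middle term has $L^q$ norm $\tO(\zeta\sqrt t)$, by the cumulant bound used in Lemma \ref{lem:linear}. Its oscillation on unit balls is $\tO(z\sqrt t)$. Both are smaller than $t\nu\ge\Lambda^{29}\sqrt\delta$ by a factor of at least $\Lambda^2$. By a union bound over a unit net, with probability $1-o(1)$ the drift is $t\,\Em b+o(t\nu)$ on the whole ball.

Run the $K^t$-chain for $\lceil1/(4\delta t\nu)\rceil\le\delta^{-3/2}$ steps. During each step the walk moves at most $tR$. By Azuma's inequality, with probability $1-o(1)$ the walk stays within $o(1/\delta)$ of a straight path of length about $1/(4\delta)$ in the direction $\vec u=\Em b/\nu$. Hence the strip $\{|x\cdot\vec u|<1/(8\delta)\}$ is biased. It contains the unit ball of the original coordinates.
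\end{proof}

\section{Divergence of the Green's function}\label{sec:green}

We now assume the second alternative of Lemma \ref{lem:alternative} and prove recurrence. This will complete the proof of Proposition \ref{prop:criterion}. Let $\mathbf G=\bigcap_n\mathcal G_n$. Then $\Pm(\mathbf G)\ge1-\sum_n\delta_n^{200}\ge0.99$.

\subsection{The contribution of each level}

Let $\varphi_0\ge0$ be a smooth function supported in $B(0,1)$ with $\int\varphi_0=1$. Given $\varphi_n$, let $\psi_n(x)$ be the expected sum of $\varphi_n$ over the positions of the $\tK_n$-chain during one $K_{n+1}$-step from $x$, with the final position excluded. Put $\varphi_{n+1}=K_{n+1}\psi_n$. By induction, $\varphi_n$ is supported in the ball $B(0,R_n)$ of level $n$.

The $\tK_n$-chain is the $K_n$-chain observed at increasing stopping times. Hence
\[
\sum_kK_n^k\varphi_n\ge\sum_k\tK_n^k\varphi_n=\psi_n+\sum_kK_{n+1}^k\varphi_{n+1},
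\]
and so
\begin{equation}\label{eq:green}
\sum_kK_0^k\varphi_0(0)\ge\sum_n\psi_n(0).
\end{equation}
If the left side is infinite, then the walk has an infinite expected number of visits to a finite set, and is recurrent. It therefore suffices to show that the right side is infinite with positive probability.

Let $m_n=\int\varphi_n$, computed in the coordinates of level $n$. Define deterministic profiles by setting $\bar\varphi_0=\varphi_0$ and letting $\bar\varphi_{n+1}$ be the function $\sum_{N\le k<2N}P^k\bar\varphi_n$, smoothly cut off between radii $R_{n+1}/2$ and $R_{n+1}$ in the coordinates of level $n+1$, and normalized to have integral $1$. The $\bar\varphi_n$ and their gradients have uniformly bounded norms.

\begin{lem}\label{lem:shape}
On $\mathbf G$, we have $\|\varphi_n/m_n-\bar\varphi_n\|\le\Lambda_n^{O(1)}\sqrt{\delta_n}$ and $\psi_n(0)\ge c\lambda_nm_n$.
\end{lem}

\begin{proof}
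On $\mathbf G$, up to errors that are negligible relative to $\|\varphi_n\|$,
\begin{equation}\label{eq:phi}
\psi_n=\sum_{k<N}K^k\varphi_n,\qquad\varphi_{n+1}=\sum_{N\le k<2N}K^k\varphi_n .
\end{equation}
By Lemma \ref{lem:expand}, replacing $K$ by $P$ costs $\Lambda^{O(1)}z\|\varphi_n\|$. Let $e_n=\|\varphi_n/m_n-\bar\varphi_n\|$. The function inside this norm has integral zero and is supported in $B(0,R)$. So $\sum_{N\le k<2N}P^k$ maps it to a function of norm $\tO(e_n/\Lambda)$ at the next level. Thus
\[
e_{n+1}\lesssim e_n/\Lambda+\Lambda^{O(1)}z,
\]
and the first assertion follows by induction from $e_0=0$. For the second, use $P^k\varphi_n(0)\ge cm_n/k$ for $R^2\le k<N$.
\end{proof}

Return to the notation of Section \ref{sec:flow}, with base level $n$ and shift $s=t_1+\dots+t_{j-1}$. Define
\[
A_\pm=\int V\Gamma_\pm\bar\varphi_n,\qquad M_\pm=\sum_{i,j\ge0}w^\pm_{i+j+1}\int VP^iVP^j\bar\varphi_n,
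\]
\[
\xi_n=(A_+-A_-)+(M_+-M_-)-\tfrac12(A_+^2-A_-^2).
\]

\begin{lem}\label{lem:increment}
We have
\[
\Em\Big[\Big|\log\frac{m_{n+J+1}}{m_{n+J}}-\xi_n\Big|\,\mathbf 1_{\mathbf G}\Big]\lesssim\frac{\delta_n}{\Lambda_n},\qquad
\Em\xi_n\ge-\tfrac12\lambda_{n+J}\delta_{n+J}-\tO\Big(\frac{\delta_n}{\Lambda_n}\Big).
\]
\end{lem}

\begin{proof}
Iterating \eqref{eq:phi} gives $\varphi_{n+j}=\sum_{t+s\le k<2t+s}K^k\varphi_n$, up to a negligible relative error. Integrate, expand, and use \eqref{eq:ward}. For $j=J$ and $j=J+1$ we get
\[
m_{n+j}=(\det\Sigma_\pm)^{-1/2}\,m_n\big(1+\hat A_\pm+\hat M_\pm+O(\delta^{1.4})\big),
\]
where the hats mean that $\bar\varphi_n$ is replaced by $\varphi_n/m_n$. Take logarithms and subtract. The determinants contribute $\tO(\delta/\Lambda)$ by Proposition \ref{prop:flow}(b). Removing the hats from the quadratic terms costs $O(\delta^{1.4})$ by Lemma \ref{lem:shape}.

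For the linear term, put $\alpha(x)=\int\Vo[\gamma(\cdot-x)](y)\,dy$. Then
\[
(\hat A_+-\hat A_-)-(A_+-A_-)=\int\big(\alpha(x)-\alpha(0)\big)\Big(\frac{\varphi_n}{m_n}-\bar\varphi_n\Big)(x)\,dx .
\]
The variable $\nabla\alpha(x)$ is an integral of centered local variables, so
\[
\|\nabla\alpha(x)\|_{L^2}^2\lesssim\zeta^2\int(\sqrt{t_-}+|y|)^{-4}\,dy\lesssim\zeta^2/t_- .
\]
By Lemma \ref{lem:shape}, the difference above has expected absolute value at most $\Lambda^{O(1)}\delta\,t_-^{-1/2}$ on $\mathbf G$. This is at most $\delta/\Lambda$ by the choice of $J$, which proves the first assertion.

By \eqref{eq:ward}, $\Em A_\pm=\Em M_\pm=0$. Moreover,
\[
\Em[A_+^2-A_-^2]=\Em\Big[\int\Vo\gamma\bar\varphi_n\ \int\Vo(\gamma'+2P^0)\bar\varphi_n\Big].
\]
The part with $P^0$ is $\tO(\zeta^2\sup|\nabla\gamma|)$ by locality. In the rest, make the replacements used in Claim \ref{claim:square}, and also replace $\bar\varphi_n$ by a unit mass at the origin. The cost is $\tO(\zeta^2t_-^{-1/2})$. By \eqref{eq:log} and \eqref{eq:Jlarge},
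\[
\Em[A_+^2-A_-^2]=\lambda_{n+J}\tr\Delta+\tO(\delta/\Lambda).
\]
Finally, $\tr\Delta\le\delta_{n+J}+O(\delta^{1.4})$.
\end{proof}

Put $S_n=\sum_{k<n}(\xi_k-\Em\xi_k)$ and $p_n=\lambda_{n+J}\delta_{n+J}$. The errors in Lemma \ref{lem:increment} are summable. By \eqref{eq:sumdelta}, almost surely on $\mathbf G$ there is a $c(\omega)>0$ with $m_{n+J}\ge c(\omega)\,\delta_{n+J}\,e^{S_n}$ for all $n$. Lemma \ref{lem:shape} now gives, with a new $c(\omega)>0$,
\begin{equation}\label{eq:series}
\sum_n\psi_n(0)\ge c(\omega)\sum_np_ne^{S_n},\qquad\text{where}\quad\sum_np_n=\infty .
\end{equation}

\subsection{The fluctuations across levels}

It remains to prevent $S_n$ from drifting to $-\infty$ too regularly. We use the fact that distant levels are nearly independent.

\begin{lem}\label{lem:cumulants}
The fourth cumulants of the $\xi_n$ satisfy $\sum_{n_1,\dots,n_4}|\operatorname{cum}(\xi_{n_1},\dots,\xi_{n_4})|\le1$.
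\end{lem}

\begin{proof}
We have $\|\xi_n\|_{L^8}\le\delta_n^{0.4}$. We need two further properties.

First, for $r\ge1/\delta_n$, the variable $\xi_n$ is within $e^{-r}$ in $L^8$ of a function of the environment in the ball $B(0,r)$ of level $n$. This follows from the Gaussian tails of the kernels.

Second, for a lattice point $x$, let $\xi_n(x)$ be the variable $\xi_n$ for the environment translated by $x$. It is obtained by translating the smooth profile $\bar\varphi_n$. Hence $\|\xi_n(x)-\xi_n\|_{L^8}\le|x|$ for $|x|\le1$, where $|x|$ is measured at level $n$.

Let $F$ be a product of at most three $\xi$'s with indices at least $n$. Let $\rho<1$ exceed the diameter of a fundamental cell at level $n$, and set
\[
\theta=\big\|\Em[F\mid\omega\text{ on }B(0,\rho)]-\Em F\big\|_{L^2}.
\]
Choose $c/\rho$ lattice points $x_i\in B(0,\sqrt\rho)$ such that the balls $B(x_i,\rho)$ are disjoint. By stationarity and the second property, each of the variables $\Em[F\mid\omega\text{ on }B(x_i,\rho)]-\Em F$ has $L^2$ norm at least $\theta-C\sqrt\rho$. These variables are orthogonal projections of $F$ onto mutually orthogonal subspaces. Bessel's inequality gives
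\begin{equation}\label{eq:bessel}
\theta\le C\sqrt\rho .
\end{equation}

Now order four indices, and let the largest gap between consecutive ones run from $k$ to $k+g$. Suppose $g\ge20/a$. Up to an error $\exp(-2^g/\delta_k)$, the factors with index at most $k$ depend only on the ball of radius $2^g/\delta_k$ at level $k$. At level $k+g$, this ball lies in a ball of radius $\rho=\delta_k^{-1}(4/\Lambda_k)^g$. By \eqref{eq:bessel}, all joint moments factor across the gap up to an error $C\sqrt\rho$. So the cumulant is at most $C\delta_k^22^{-g}$.

If $g<20/a$, the cumulant is at most $C\delta_k^{1.6}$. There are $O((1+g)^2)$ quadruples with given $k$ and $g$. The total is therefore at most $C\sum_k\delta_k^{1.6}$, which is at most $1$ for small $\delta_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
By Lemma \ref{lem:alternative}, we may assume the setting of this section. Let
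\[
T_n=\sum_{k\le n}p_kS_k\Big/\sum_{k\le n}p_k .
\]
This is a linear combination of the centered $\xi_k$ with coefficients in $[0,1]$. Writing $\sigma^2=\Em T_n^2$, Lemma \ref{lem:cumulants} gives $\Em T_n^4\le3\sigma^4+1$.

If $\sigma\le1$, then $\Pm(T_n\ge-2)\ge\frac34$ by Chebyshev's inequality. If $\sigma>1$, then $\Em T_n^4\le4\sigma^4$, and H\"older's inequality gives $\Em(T_n)_+=\frac12\Em|T_n|\ge\sigma/4$. Hence $\Pm(T_n>0)\ge\frac1{16}$ by the Cauchy--Schwarz inequality.

So with probability at least $\frac1{16}$, we have $T_n\ge-2$ for infinitely many $n$. For those $n$, Jensen's inequality gives
\[
\sum_{k\le n}p_ke^{S_k}\ge e^{T_n}\sum_{k\le n}p_k\ge e^{-2}\sum_{k\le n}p_k .
\]
Since $\Pm(\mathbf G)\ge0.99$, \eqref{eq:green} and \eqref{eq:series} show that the walk is recurrent with positive probability, and hence almost surely.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

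\begin{proof}[Proof of Theorem \ref{thm:weak}]
Take $\beta=\frac1{10}$, a small $\delta$ depending only on $\pi_0$, and $T=\lceil\delta^{-4}\rceil$. Choose coordinates in which $T$ steps of the lazy homogeneous walk with vector $\pi_0$ have covariance $\Id$. Let $K$ be the law of the walk at time $T$, stopped early if it reaches distance $R/4$.

Suppose first that $\omega\equiv\pi_0$. By the local central limit theorem, $K(x,\cdot)$ is within $CT^{-1/2}$ of $P(x,\cdot)$ in total variation. Distinct lattice points are at distance at least $cT^{-1/2}$. So \eqref{eq:Y} holds with $Y=CT^{(\beta-1)/2}\le\delta/2$.

With $\delta$ fixed, the best $Y$ in \eqref{eq:Y} is a bounded continuous function of finitely many transition vectors. Hence $\|Y\|_{L^q}\le\delta$ when $\varepsilon$ is small enough, and Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rare}]
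Apply Theorem \ref{thm:weak} with $\pi_0$ uniform. The law is symmetric, and $\Em|\omega^0-\pi_0|\le2(1-p)$.
\end{proof}

For the rest of this section, assume the quenched invariance principle. Use linear coordinates in which the limiting Brownian motion is isotropic. We first show that planarity makes harmonic functions H\"older continuous.

\begin{lem}\label{lem:holder}
There is an absolute $\beta_0\in(0,\frac15]$ with the following property. Let $H_L$ be the least number such that $|u(x)-u(y)|\le H_L(|x-y|/L)^{\beta_0}$ on $B(0,L)$ for every $u$ that is $\omega$-harmonic in $B(0,2L)$ and bounded by $1$. Then each moment of $H_L$ is bounded uniformly in $L$.
\end{lem}

\begin{proof}
Choose an absolute $\rho$ so large that Brownian motion started at radius $\sqrt\rho$ surrounds the origin by a closed loop, before leaving $\{2<|x|<\rho/2\}$, with probability greater than $0.9$. Call an annulus with radii $r$ and $\rho r$ \emph{good} if the walk from a fixed lattice point $x_0$ near its middle circle surrounds the inner ball, before leaving the annulus, with quenched probability at least $0.9$. This event depends only on the environment in the annulus. By the invariance principle and stationarity, its probability is at least $1-\epsilon$ for all $r\ge r_0(\epsilon)$.

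Let $u$ be harmonic with values in $[0,1]$ in the outer ball of a good annulus. Let $M$ and $m$ be its maximum and minimum on the inner ball. By the maximum principle, there are lattice paths across the annulus on which $u\ge M$ and $u\le m$, respectively. A surrounding loop meets both paths. Optional stopping gives
\[
0.9M\le u(x_0)\le0.9m+0.1,
\]
so $M-m\le\frac19$. Thus each good annulus reduces the oscillation by a factor of $9$.

For each $k$ with $\rho^{-k}L\ge r_0$, cover $B(0,L)$ by $C\rho^{2k}$ balls of radius $\rho^{-k}L$. Each is surrounded by $k-1$ disjoint annuli in $B(0,2L)$. The probability that some ball has fewer than half of its annuli good is at most $C_\epsilon(2\rho^2\sqrt\epsilon)^k$. If there is no such ball, the oscillation on each ball is at most $C3^{-k}$. Take $\beta_0=\min(\frac15,\log3/\log\rho)$, and choose $\epsilon$ small in terms of the desired moment. Scales below $r_0$ cost only a constant factor.
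\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qip}]
Take $\beta=\beta_0/2$, a small $\delta$, and $\eta=\delta^{20}$. Divide lengths by a large $L$. Let $\chi_\eta$ be a smooth radial bump of integral $1$ at scale $\eta$, supported in $B(0,\eta)$, and define
\[
Qf(x)=\int\chi_\eta(x-y)\,E^x_\omega\big[f(\text{exit point from }B(y,2\eta))\big]\,dy .
\]
The Brownian analogue $\bar Q$ is convolution with a bounded radial density at scale $\eta$. Let $\sigma^2\Id$ be its covariance, and let $M=\lfloor\sigma^{-2}\rfloor$. A step of $K$ consists of one $Q$-step followed by $M-1$ more, stopped early at distance $R/4$ from the position after the first step.

By Lemma \ref{lem:holder}, $Q$ maps functions bounded by $1$ to $\beta_0$-H\"older functions on $B(0,R)$. The corresponding operator norm is at most $\eta^{-1/2}$ in $L^{2q}$, if $\delta$ is small. The same then holds for $K$.

Apply the invariance principle at a finite net of starting points. Together with the equicontinuity from Lemma \ref{lem:holder}, it shows that $Qf-\bar Qf\to0$ in probability as $L\to\infty$. The convergence is uniform on bounded sets and over $f$ in any H\"older ball, with $f$ extended to $\R^2$. By the local central limit theorem, $\bar Q^M$ and $\bar Q^{M-1}$ are within $O(\eta)$ of convolution with $g_1$ in total variation. Early stopping has negligible probability for the $\bar Q$-chain. Therefore, with probability tending to $1$ as $L\to\infty$,
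\[
\sup_{B(0,5)}|Kf-Pf|\le C\eta\ \text{ if }\|f\|\le1,\qquad\sup_{B(0,5)}|Kf-PQf|\le C\eta\ \text{ if }|f|\le1 .
\]
Interpolating between the supremum norm and the $\beta_0$-H\"older norm gives \eqref{eq:Y} with $\|Y\|_{L^q}\le C\eta^{1/4}\le\delta$, for all large $L$.

By the invariance principle, the probability of leaving a strip on a given side tends to $\frac12$ as its width grows, uniformly in its direction. So for large $L$, no strip containing the unit ball of our coordinates is biased. Proposition \ref{prop:criterion} gives recurrence.
\end{proof}

\section{Concluding Remarks and Further Questions}\label{sec:questions}

We have not proved recurrence for symmetric laws of arbitrary strength. Theorem \ref{thm:qip} reduces that problem to the invariance principle, and Proposition \ref{prop:criterion} reduces it to an estimate at a single scale. Holmes and Salisbury \cite{HS17} conjectured a form of recurrence for the planar orthant model at $p=\frac12$, which is strongly disordered and not elliptic. Our results do not cover it.

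\begin{question}
Does every symmetric elliptic i.i.d.\ environment on $\Z^2$ satisfy the hypothesis of Proposition \ref{prop:criterion} at some scale?
\end{question}

For laws that are not symmetric, the second alternative in Theorem \ref{thm:weak} describes one scale only. The proof of Lemma \ref{lem:alternative} produces a nearly constant drift at that scale, but we have not followed it further.

\begin{question}
Under uniform ellipticity, can the biased strip in Theorem \ref{thm:weak} be replaced by a nonzero limiting velocity? This would show that a weakly disordered planar walk is recurrent exactly when its velocity vanishes.
\end{question}

Finally, we used only an upper bound on $\tau_n$ and a lower bound on the Green's function. For isotropic, non-balanced disorder, we expect both to be sharp. The sum $S_n$ should then behave like a Brownian motion run for time $2\log\log L$, where $L$ is the length scale. This suggests the following, which we have not proved.

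\begin{question}
Let $G_L$ be the quenched expected number of visits to the origin before leaving the ball of radius $L$. For such environments, does $\log G_L/\sqrt{2\log\log L}$ converge in law to the absolute value of a standard normal variable?
\end{question}

\begin{thebibliography}{99}

\bibitem{BZ} E.~Bolthausen and O.~Zeitouni. Multiscale analysis of exit distributions for random walks in random environments. \emph{Probab. Theory Related Fields}, 138:581--645, 2007.

\bibitem{BP} A.~Bou-Rabee and Y.~Peres. The randomly oriented Manhattan lattice in 2D is transient. arXiv:2609.07621, 2026.

\bibitem{BK} J.~Bricmont and A.~Kupiainen. Random walks in asymmetric random environments. \emph{Comm. Math. Phys.}, 142:345--420, 1991.

\bibitem{DL} B.~Derrida and J.~M. Luck. Diffusion on a random lattice: weak-disorder expansion in arbitrary dimension. \emph{Phys. Rev. B}, 28:7183--7190, 1983.

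\bibitem{Fisher} D.~S. Fisher. Random walks in random environments. \emph{Phys. Rev. A}, 30:960--964, 1984.

\bibitem{Freedman} D.~A. Freedman. On tail probabilities for martingales. \emph{Ann. Probab.}, 3:100--118, 1975.

\bibitem{HS17} M.~Holmes and T.~S. Salisbury. Conditions for ballisticity and invariance principle for random walk in non-elliptic random environment. \emph{Electron. J. Probab.}, 22, 2017. arXiv:1612.04761.

\bibitem{HS26} M.~Holmes and T.~S. Salisbury. The velocity is deterministic in random walk in 2-valued i.i.d.\ random environment. arXiv:2610.40464, 2026.

\bibitem{Kalikow} S.~A. Kalikow. Generalized random walk in a random environment. \emph{Ann. Probab.}, 9:753--768, 1981.

\bibitem{Lawler} G.~F. Lawler. Weak convergence of a random walk in a random environment. \emph{Comm. Math. Phys.}, 87:81--87, 1982.

\bibitem{Luck} J.~M. Luck. Diffusion in a random medium: a renormalization group approach. \emph{Nuclear Phys. B}, 225:169--184, 1983.

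\bibitem{OAI1} OpenAI. A directional zero--one law under strict ellipticity. Preprint, github.com/openai/math, 2026.

\bibitem{OAI2} OpenAI. Directional transience implies ballisticity. Preprint, github.com/openai/math, 2026.

\bibitem{Slonim} D.~J. Slonim. Random walks in random environments with rare anomalies. arXiv:2311.00062, 2023.

\bibitem{Solomon} F.~Solomon. Random walks in a random environment. \emph{Ann. Probab.}, 3:1--31, 1975.

\bibitem{SZ} A.-S. Sznitman and O.~Zeitouni. An invariance principle for isotropic diffusions in random environment. \emph{Invent. Math.}, 164:455--567, 2006.

\bibitem{Zeitouni} O.~Zeitouni. Random walks in random environment. In \emph{Lectures on Probability Theory and Statistics}, volume 1837 of \emph{Lecture Notes in Math.}, pages 189--312. Springer, 2004.

\end{thebibliography}

\end{document}
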